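\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\mbo}{\mathbb{O}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
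\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\begin{center}
{\LARGE\bf Springer Fibres and the Fusion Rules\\[2mm] of Exceptional $\W$-Algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{8mm}

\noindent\textbf{Abstract.}
We determine the modular data, and hence the fusion rules, of all exceptional affine $\W$-algebras, for every simple Lie algebra and every admissible level. First, we prove a Kirillov type formula for traces on an arbitrary finite $W$-algebra. It attaches to each simple module of an exceptional $\W$-algebra a vector in the top homology of a Springer fibre. Second, we prove a Weyl-Kac type formula for the trace functions of these modules. Third, we show that the $S$-matrix is a finite Fourier transform with coefficients in the Springer representation.

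\vspace*{8mm}

\section{Introduction}

Let $\g$ be a simple Lie algebra of rank $\ell$, and let $k=-h^\vee+\ka$ be an admissible level, with $\ka=p/q$ in lowest terms. The associated variety of the simple affine vertex algebra $V_k(\g)$ is the closure of a nilpotent orbit $\mbo_q$ \cite{A15a}. For $f\in\mbo_q$ the simple $\W$-algebra $\W=\W_k(\g,f)$ is called \emph{exceptional}. This class contains the affine vertex algebras at positive integer level, the Virasoro minimal models and the minimal series of principal $\W$-algebras. We always use the conformal structure given by the Dynkin grading. We work with Ramond twisted modules, which are untwisted when $f$ is even, and which correspond to untwisted modules by spectral flow in general.

Arakawa proved that $\W$ is lisse \cite{A15a}. Arakawa and van Ekeren proved that its Zhu algebra is semisimple and deduced that its trace functions are modular invariant \cite{AE23}. McRae then proved that $\W$ is always rational \cite{Mc}. These results show that $\W$ has an $S$-matrix and a fusion ring, but they do not compute them.

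The computation has been carried out for principal $f$ \cite{FKW,AE19}, for subregular $f$ in simply laced types \cite{AE23}, and, by Arakawa, Blatt, van Ekeren and Yan, for most cases in type $A$ and some others \cite{ABEY}. Related results on modular transformations are in \cite{KW08,KW24,SXY,AEL}. The method of \cite{FKW,AE23,ABEY} realises each simple $\W$-module as the reduction of a highest weight module integrable with respect to $\g_0$. It requires a good even grading, and it only produces modules fixed by the component group $\Gamma$ of the centraliser of $f$. Fasquel showed that $\Gamma$ moves some simple modules already for $\mathfrak{sp}_4$ \cite{Fa}. Modules in one $\Gamma$-orbit have the same character, so the transformation law of characters alone cannot determine the $S$-matrix.

In this paper we treat all exceptional $\W$-algebras together. Let $\CB_f$ be the Springer fibre of $f$, put $d=\dim\CB_f$, and let
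\[
H=H_{2d}(\CB_f,\C).
\]
The Weyl group $W$ and the group $\Gamma$ act on $H$ and preserve the form $(\cdot|\cdot)$, defined as $(-1)^d$ times the intersection form in the resolved Slodowy slice. Let $\CA$ be the set of $W$-conjugates of the weights $\lambda+\rho$, where $\lambda$ runs over the highest weights of the irreducible highest weight $V_k(\g)$-modules. For $\mu\in\CA$ let $\Delta(\mu)$, $W(\mu)$ and $\wh W(\mu)$ be its integral root system and its finite and affine integral Weyl groups. Let $\pi_\mu$ be the product of the coroots of $\Delta(\mu)$ which are positive on $\mu$, and put
\[
H_\mu=\{\ga\in H\mid w\ga=\eps(w)\ga\text{ for all }w\in W(\mu)\}.
\]

\begin{mainthm}[Theorems \ref{thm:orth} and \ref{thm:char}]\label{main:char}
The simple $\W$-modules $\bL(E)$ are indexed by a disjoint union of finite sets $\Fin(\mu)$, $\mu\in\CA/W$. The elements $E\in\Fin(\mu)$ correspond $\Gamma$-equivariantly to the vectors $e_E$ of a real orthonormal basis of $H_\mu$. The normalised character of $\bL(E)$, whose top component is $E$, equals
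\[
\frac{\dim E}{|W(\mu)|\,\eta(\tau)^{\dim\g^f}}\sum_{w\in\wh W(\mu)}\eps(w)\frac{\pi_\mu(w\mu)}{\pi_\mu(\mu)}\,e^{\pi i\tau|w\mu|^2/\ka}.
\]
\end{mainthm}

Every $\mu\in\CA$ can be written as $\nu-\ka\beta$ with $\nu$ in the weight lattice $P$ and $\beta$ in the coweight lattice $\check P$. Let $Q$ and $\check Q$ be the root and coroot lattices, and put $\DD=(P+\ka\check P)/(Q\cap\ka\check Q)$. Our principal result is the following.

\begin{mainthm}[Theorem \ref{thm:S}]\label{main:S}
Let $E\in\Fin(\mu)$ and $E'\in\Fin(\mu')$, where $\mu=\nu-\ka\beta$ and $\mu'=\nu'-\ka\beta'$. The $S$-matrix of $\W$ is given by
\begin{equation}\label{eq:S}
\begin{split}
S_{E,E'}={}&\frac{i^d\,e^{2\pi i[(\nu,\beta')+(\nu',\beta)]}}{\sqrt{|\DD|\,|W(\mu)|\,|W(\mu')|}}
\left(\sum_{w\in W}\eps(w)e^{-2\pi i\frac qp(w\nu,\nu')}\right)\\
&\times\left(\sum_{y\in W}\eps(y)\,(ye_E|e_{E'})\,e^{-2\pi i\frac pq(y\beta,\beta')}\right).
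\end{split}
\end{equation}
\end{mainthm}

The fusion rules follow by the Verlinde formula (Theorem \ref{thm:fusion}). The vectors $e_E$ are described explicitly in Theorem \ref{thm:explicit}. If $\Delta(\mu)$ is the root system of a Levi subalgebra, they are the normalised classes of certain smooth components of $\CB_f$. Otherwise there are at most three of them, and they are determined by the action of $\Gamma$ up to a choice which does not affect \eqref{eq:S}.

For $f=0$ the module $H$ is the sign representation and \eqref{eq:S} is the Kac-Peterson formula. For principal $f$ it is the trivial representation and we obtain the formula of \cite{FKW}. For subregular $f$ in simply laced type, $H$ is the reflection representation and $e_E$ is proportional to a root. This explains the degenerate Weyl sums found in \cite{AE23}.

Both theorems rest on a result about the finite $W$-algebra $A=U(\g,f)$ of an arbitrary nilpotent element.

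\begin{mainthm}[Theorem \ref{thm:trace}]\label{main:trace}
There is a filtered isomorphism $A/[A,A]\cong(H^*\otimes\C[\h^*])^W$. It is linear over the centre, its leading term is given by period integrals on the Slodowy slice, and it takes tensoring with finite dimensional $\g$-modules to difference operators on $\h^*$.
\end{mainthm}

Etingof and Schedler \cite{ES}, using \cite{HK}, showed that $A/[A,A]$ is free of rank $\dim H$ over the centre, and we use their theorem. The relation between finite dimensional $A$-modules and $H$ is due to Dodd \cite{Do}, Losev and Ostrik \cite{LO}, and Bezrukavnikov and Losev \cite{BL}. In particular the equality $|\Fin(\mu)|=\dim H_\mu$ is a special case of \cite{BL}. Dhillon and F{\ae}rgeman \cite{DF} relate Hochschild homology of Whittaker categories to microstalks of character sheaves, and our construction is close to theirs in spirit. Integration over cycles in complex coadjoint orbits goes back to Rossmann \cite{Ro}. What we need beyond these works is a formula for the traces themselves, with control of degrees, which compares central characters in different cosets of $P$.

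Let us describe the rest of the proof. We apply Drinfeld-Sokolov reduction to modules whose graded pieces are Whittaker modules, and this gives all simple $\W$-modules. Their trace functions are theta series with polynomial coefficients, of which only the leading terms are explicit. The leading terms suffice to show that the true $S$-matrix differs from \eqref{eq:S} by a unipotent matrix. We prove an orthogonality relation for $A$-modules which shows that \eqref{eq:S} is unitary. The true $S$-matrix is unitary too, so the two agree.

\section{Admissible Weights and Springer Fibres}\label{sec:prelim}

We identify $\g$ with $\g^*$, and the Cartan subalgebra $\h$ with $\h^*$, by the invariant form for which long roots have norm $2$. Let $\Delta$ be the root system, $r^\vee$ the lacing number, $G$ the simply connected group and $U=U(\g)$. All weights are shifted by $\rho$. Thus $M(\mu)$ and $L(\mu)$ have highest weight $\mu-\rho$, and the centre $Z(\g)=\C[\h^*]^W$ acts on them by evaluation at $\mu$. We put $\Delta(\mu)=\{\alpha\in\Delta\mid\langle\mu,\alpha^\vee\rangle\in\Z\}$. For regular $\mu$ let $J_\mu$ be the maximal ideal of $U$ with central character $\mu$. Its associated variety has dimension $|\Delta|-|\Delta(\mu)|$, see \cite[proof of Theorem 3.6]{AE23}.

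Put $\Lambda=P+\ka\check P$ and $\Lambda'=Q\cap\ka\check Q$, so that $\DD=\Lambda/\Lambda'$. From $r^\vee P\subset\check P\subset P$ we find
\[
(\Lambda,\ \Lambda',\ P\cap\ka\check P)=
\begin{cases}(\frac1qP,\ p\check Q,\ p\check P)&\text{if }(q,r^\vee)=1,\\
(\frac1q\check P,\ pQ,\ pP)&\text{otherwise.}\end{cases}
\]
Hence $\Lambda'$ is an even lattice for the form $(\cdot,\cdot)/\ka$, with dual $\Lambda$, and
\[
(w,y)\cdot(\nu-\ka\beta)=w\nu-\ka y\beta
\]
is a well defined action of $W\times W$ on the discriminant form $\DD$.

The affine Weyl group acts on $\h^*$ at level $\ka$ as $W\ltimes\ka\check Q$. For $\mu=\nu-\ka\beta\in\Lambda$ the integral Weyl group $\wh W(\mu)$ is the conjugate of $W\ltimes\Lambda'$ by the translation by $-\ka\beta$. So
\[
\wh W(\mu)\mu=W\nu-\ka\beta+\Lambda'.
\]
By \cite{KW89,A16} the shifted highest weights of the irreducible highest weight $V_k(\g)$-modules are the $\mu\in\Lambda$ which are regular and dominant for $\wh W(\mu)$. Since $\ka>0$, the points of least norm in the orbit of such a weight form the set $W(\mu)\mu$. Therefore $\CA$ consists of the $\mu\in\Lambda$ which are regular for $\wh W(\mu)$ and have least norm in $\wh W(\mu)\mu$.

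\begin{lemma}\label{lem:orbits}
The set $\CA/W$ parametrises the $W\times W$-orbits in $\DD$ on which the first factor acts freely. The stabiliser of the class of $\mu\in\CA$ is $1\times W(\mu)$. Every point outside these orbits is fixed by a reflection of the first factor.
\end{lemma}
\begin{proof}
Stabilisers in an affine Weyl group are generated by reflections, so the first and last claims follow from the description of $\CA$. For $\alpha\in\Delta(\mu)$ we have $\ka(\beta-s_\alpha\beta)\in\Lambda'$, so $1\times W(\mu)$ fixes the class of $\mu$. If $(w,y)$ fixes it, then $y^{-1}\mu$ is a point of least norm in $\wh W(\mu)\mu$. Hence $y\in W(\mu)$, and then $w=1$ by regularity.
\end{proof}

Now let $f$ be any nilpotent element and $\{e,h,f\}$ an $\mathfrak{sl}_2$-triple. Put $x_0=h/2$, let $\g=\bigoplus_j\g_j$ be the grading by $\ad x_0$, and let $\CS=f+\g^e$. Then $\dim\g^f=\ell+2d$. Let $G^\natural$ be the centraliser of the triple in the adjoint group, with component group $\Gamma$.

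Let $\wt\CS$ be the preimage of $\CS$ in the Grothendieck resolution $\wt\g$. The map $\wt\CS\to\h^*$ is smooth and topologically trivial \cite{Sl}. Its fibres $\wt\CS_\mu$ are symplectic of dimension $2d$, and $\wt\CS_0$ retracts onto $\CB_f$. So $H_{2d}(\wt\CS_\mu)=H$ for all $\mu$. For regular $\mu$ we have $\wt\CS_\mu=\CS\cap G\mu=\wt\CS_{w\mu}$, and this defines the Springer action of $W$ on $H$. There is a decomposition
\begin{equation}\label{eq:springer}
H=\bigoplus_{\psi\in\operatorname{Irr}\Gamma}H^\psi,\qquad H^\psi=\psi\otimes\sigma_\psi,
\end{equation}
defined over $\mathbb R$, in which the nonzero $\sigma_\psi$ are distinct irreducible $W$-modules. The invariant bilinear form $(\cdot|\cdot)$ is positive definite on real classes \cite{dCM}.

Let $\omega_\mu$ be the symplectic form of $\wt\CS_\mu$, scaled so that for $\mu\in P$ it represents the first Chern class of the line bundle of weight $\mu$, with ample bundles corresponding to regular dominant weights. We define the period map
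\[
\Per:\C[\CS]/\{\C[\CS],\C[\CS]\}\to\CP:=(H^*\otimes\C[\h^*])^W,\qquad
\Per(a)(\mu)=[a\,\omega_\mu^d/d!].
\]
If $a$ has Kazhdan degree $n$, where $\g_j$ has degree $1-j$, then $\Per(a)$ is holomorphic and homogeneous of degree $n+d$. So it is indeed a polynomial. Let $\CP_n\subset\CP$ be the subspace of polynomials of degree at most $n+d$.

\section{Traces on Finite $W$-Algebras}\label{sec:traces}

In this section and the next $f$ is arbitrary. Put $\chi=(f,\cdot)$, and let $\m$ be the sum of $\g_{\ge1}$ and a Lagrangian subspace of $\g_{1/2}$. We may assume that the triple and $\m$ are defined over the split real form. Put $D=\dim\m$, $Y=U\otimes_{U(\m)}\C_\chi$ and $A=\End_U(Y)^{\mathrm{op}}\subset Y$. The Kazhdan filtration $F_nA$ satisfies $\gr A=\C[\CS]$, and the centre of $A$ is $Z(\g)$. We write $U_\mu$, $Y_\mu$ and $A_\mu$ for the central reductions.

A $\g$-module is called \emph{Whittaker} if $y-\chi(y)$ acts locally nilpotently for all $y\in\m$. By Skryabin's theorem $\Wh=\Hom_U(Y,-)$ is an equivalence from Whittaker modules to $A$-modules, and $H^{>0}(\m,N\otimes\C_{-\chi})=0$ for Whittaker $N$ \cite{GG}. For a finite dimensional $\g$-module $V$ we transport $V\otimes(-)$ to a functor $V\circledast(-)$ on $A$-modules. The module $V^*\otimes Y$ is filtered by copies of $Y$, so it is a direct sum of them. For $a\in A$ the endomorphism $1\otimes a$ of $V^*\otimes Y$ is therefore a matrix over $A$. Its trace defines an endomorphism $\tr_V$ of $A/[A,A]$, and $\Tr_{V\circledast E}=\Tr_E\circ\tr_V$ for finite dimensional $E$.

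\begin{thm}\label{thm:trace}
There is a $\Gamma$-equivariant isomorphism $T:A/[A,A]\to\CP$ with the following properties.
\begin{enumerate}
\item We have $T(F_nA)=\CP_n$. If $a\in F_nA$ has symbol $\bar a$, then $T(a)-\Per(\bar a)$ has degree less than $n+d$.
\item $T(za)=zT(a)$ for $z\in Z(\g)$.
\item $T(\tr_Va)(\mu)=\sum_\nu\dim V_\nu\cdot T(a)(\mu+\nu)$.
\end{enumerate}
\end{thm}

We construct $T$ as a composite of three maps. Let $M$ be the real unipotent group with complexified Lie algebra $\m$. Let $\delta$ be the distribution $e^{-\chi(\log m)}dm$ on $G(\mathbb R)$, supported on $M$. Then $y*\delta=\chi(y)\delta=\delta*y$ for $y\in\m$. Let $\CN$ be the span of the distributions $(\varphi\delta)*u$, with $\varphi\in\C[M]$ and $u\in U$. It is a $U$-bimodule under convolution, it is stable under multiplication by $\C[G]$, and $\CN=\C[M]\delta\otimes_{U(\m)}U$ as a right module.

We consider Lie algebra homology of $\CN$ for the adjoint action. Fix a generator $\mathsf v$ of $\bigwedge^D\m$. If $n\in\CN$ is $\ad\m$-invariant then $\mathsf v\otimes n$ is a cycle, and we write $[n]\in H_D(\g,\CN)$ for its class.

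\begin{lemma}\label{lem:t}
The map $t(a)=[a*\delta]$ vanishes on $[A,A]$, and $t(\tr_Va)=\ch_V\cdot\,t(a)$.
\end{lemma}
\begin{proof}
We first show that $\Tor^U_D(\CN,N)\cong N$ as left $U$-modules, naturally in the Whittaker module $N$. For any $U$-module $N$ the groups $\Tor^U_\bullet(\CN,N)=\Tor_\bullet^{U(\m)}(\C[M]\delta,N)$ are the homology of $\m$ with coefficients in polynomial functions $\varphi:M\to N$. Left convolution by $y\in\g$ is induced by $\varphi(m)\mapsto(\Ad(m^{-1})y)\varphi(m)$. This is clear in degree $0$, and it follows in all degrees because $\Tor$ is a universal $\delta$-functor. If $N$ is Whittaker, then the operators $y-\chi(y)$, $y\in\m$, integrate to an action of $M$. The top homology consists of the functions $\varphi_v(m)=m^{-1}v$, and $y\varphi_v=\varphi_{yv}$ for $y\in\g$, as required.

For a finite dimensional rational $M$-module $F$ put $Y_F=U\otimes_{U(\m)}(F\otimes\C_\chi)$. The Chevalley complex is a finite free resolution of $Y_F$. Its dual has cohomology only in degree $D$, equal to $Y_F^\vee=(F\otimes\C_\chi)^*\otimes_{U(\m)}U$. So there are isomorphisms, functorial for all $U$-linear maps,
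\[
\Hom_U(Y_F,N)\cong H_D(\g,N\otimes Y_F^\vee),\qquad
\Hom_{U^{\mathrm{op}}}(Y_F^\vee,\CN)\cong\Tor_D^U(\CN,Y_F)\cong Y_F.
\]
The first sends $\phi$ to the class of $\mathsf v\otimes\sum_i\phi(v_i)\otimes v_i^*$, for dual bases of $F$ and $F^*$. The second gives bimodule maps $k_F:Y_F\otimes Y_F^\vee\to\CN$ with $k_F(v\otimes v^*)=\langle v^*,m^{-1}v\rangle\delta$. By functoriality $k_{F'}\circ(\phi\otimes1)=k_F\circ(1\otimes\phi^\vee)$ for $\phi:Y_F\to Y_{F'}$. It follows that the maps
\[
t_F:\End_U(Y_F)\to H_D(\g,\CN),\qquad t_F(\phi)=\Big[\sum_ik_F(\phi(v_i)\otimes v_i^*)\Big],
\]
satisfy $t_F(\phi'\phi)=t_{F'}(\phi\phi')$ for $\phi:Y_F\to Y_{F'}$ and $\phi':Y_{F'}\to Y_F$.

Since $t_\C=t$, this proves the first claim. Since $Y_{V^*}=V^*\otimes Y$, it also gives $t(\tr_Va)=t_{V^*}(1\otimes a)$. The map $V^*\otimes Y\to\CN\otimes V^*$ which sends $v\otimes u$ to the product of $u*\delta$ with the function $g\mapsto g^{-1}v$ is $U$-linear. It agrees with $k_{V^*}$ on generators, hence everywhere. So $t_{V^*}(1\otimes a)=[\ch_V\cdot(a*\delta)]$.
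\end{proof}

\begin{lemma}\label{lem:whitehead}
An endomorphism of a $\g$-module $X$ which is a composite of a $\g$-map $X\to\g\otimes X$ and the action map $\g\otimes X\to X$ induces zero on $H_\bullet(\g,X)$.
\end{lemma}
\begin{proof}
The action map gives a morphism of universal $\delta$-functors $H_\bullet(\g,\g\otimes X)\to H_\bullet(\g,X)$, and this vanishes in degree $0$.
\end{proof}

The lemma applies to any $G$-invariant algebraic differential operator of the form $\sum_i\ad(y_i)\circ R_i$, since by averaging we may take $\sum_iy_i\otimes R_i$ to be invariant.

Next we pass to the Lie algebra. Let $\delta_0$ be the distribution $e^{-\chi(X)}dX$ supported on the real points of $\m$, and let $\CN_0$ be the module it generates over the Weyl algebra $\CD(\g)$. We grade $\CN_0$ as follows: $\delta_0$ has degree $0$, convolution by $\g_j$ has degree $1-j$, and the dual coordinates have degree $j-1$. Invariant polynomials without constant term act locally nilpotently on $\CN_0$, so $\C[[\g]]^G$ acts on it. Let $\mathsf j$ be the Jacobian of $\exp$, which is a diffeomorphism on an invariant neighbourhood of the nilpotent cone. Define $\Phi$ by
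\[
\langle\Phi n,\ \mathsf j^{1/2}\cdot(\varphi\circ\exp)\rangle=\langle n,\varphi\rangle.
\]

\begin{lemma}\label{lem:exp}
$\Phi$ is a $\g$-module map $\CN\to\CN_0$, and $\Phi(\ch_Vn)=(\ch_V\circ\exp)\Phi(n)$. For $a\in F_nA$ the element $\Phi(a*\delta)$ is $\bar a*\delta_0$ plus terms of lower degree. On $H_\bullet(\g,-)$ the map $\Phi$ intertwines $z\in Z(\g)$ with the element $\bar z\in S(\g)^G$ which has the same restriction to $\h^*$.
\end{lemma}
\begin{proof}
We have $\Phi\delta=\delta_0$. In exponential coordinates the invariant vector field of $y$ is $y+\sum_{r\ge1}c_r(\ad X)^ry$ for certain constants $c_r$. The $r$th term has degree $r$ less than $y$, and the $r$th Taylor term of $\mathsf j^{\pm1/2}$ has degree $-r$. As $\m$ consists of nilpotent elements, only finitely many terms act nontrivially on a given element of $\CN_0$. This proves all claims but the last.

Let $z$ act on test functions. By Kirillov's formula for finite dimensional characters, the invariant operator $\mathsf j^{1/2}z\mathsf j^{-1/2}-\partial(\bar z)$ kills all the functions $\mathsf j^{1/2}\ch_V\circ\exp$. Their span is dense in $\C[[\g]]^G$. So each homogeneous Taylor component of the operator kills $\C[\g]^G$, and by \cite{LS96} it lies in $\CD(\g)\ad(\g)$. Its transpose acts by zero on homology, by Lemma \ref{lem:whitehead}. Invariant operators of bounded order form a finitely generated $\C[\g]^G$-module, so again only finitely many components act nontrivially on a given chain.
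\end{proof}

Let $y_1,\dots,y_D$ be a homogeneous basis of $\m$, and let $Z\subset\g^*$ be defined by the equations $y_i=\chi(y_i)$. Then $Z\cong M_\C\times\CS$ \cite{GG}. The Fourier transform identifies $\CN_0$ with the local cohomology module $H^D_Z(\mathcal O_{\g^*})$. It sends $\delta_0$ to $\prod_i(y_i-\chi(y_i))^{-1}$, convolution to multiplication, and multiplication by $\varphi\in\C[\g]$ to the constant coefficient operator $\partial(\varphi)$.

\begin{lemma}\label{lem:res}
There is a $\C[\h^*]^W$-linear map $\Res:H_D(\g,\CN_0)\to\CP$ which intertwines $\varphi\in\C[\g]^G$ with $\partial(\varphi|_\h)$. If $n\in\CN_0^{\m}$ has degree $s$ then $\Res[n]$ is homogeneous of degree $s+d$. Moreover $\Res[\bar a*\delta_0]=\Per(\bar a)$ for $\bar a\in\C[\CS]$.
\end{lemma}
\begin{proof}
The preimage $\wt Z\cong M_\C\times\wt\CS$ of $Z$ in $\wt\g$ has codimension $D$ and is smooth over $\h^*$. Let $\lambda$ be the relative Liouville form of $\wt\g\to\h^*$, which has degree $2D+2d$. Since $\lambda$ is invariant,
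\[
u_1\wedge\dots\wedge u_r\otimes n\mapsto\pm\,n\,\iota_{u_1}\cdots\iota_{u_r}\lambda
\]
is a chain map from the Chevalley complex to the relative de Rham complex with coefficients in $\mathcal H^D_{\wt Z}(\mathcal O)$. Multiplication by $\bigwedge_id\log(y_i-\chi(y_i))$ is a quasi-isomorphism from $\Omega^{\bullet}_{\wt Z/\h^*}[-D]$ to the latter complex. A $D$-cycle therefore gives a relative de Rham class of degree $2d$ on $\wt Z$, and so a holomorphic function $\h^*\to H^*$. Up to a constant factor this is $\Res$. It is clearly $\C[\h^*]^W$-linear. Its values are $W$-equivariant functions, since at a regular point $\mu$ the construction involves only the orbit $G\mu$.

Let $y_i\in\g_{j_i}$. Under the Kazhdan action $\lambda$ has degree $D+d$, the contraction $\iota_{y_i}$ has degree $-j_i$, and $(y_i-\chi(y_i))^{-1}$ has degree $j_i-1$. This gives the degree $s+d$. In the same way the image of any homogeneous cycle is homogeneous, so all values of $\Res$ are polynomials.

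The functions $[y_i,y_j]$ vanish on $Z$. So along $\wt Z$ the form $\iota_{y_1}\cdots\iota_{y_D}\lambda$ is a constant multiple of $dy_1\cdots dy_D\wedge\omega_\mu^d$. We can therefore choose the constant factor so that $\Res[\bar a*\delta_0]=\Per(\bar a)$.

The intertwining property may be checked over the regular set $\h^*_{\mathrm{reg}}$. There $\wt\g=G/G_\h\times\h^*_{\mathrm{reg}}$, with $G_\h$ the maximal torus, and this space is \'etale over $\g^*$. The form $\lambda$ is $\pi(\mu)$ times an invariant volume form $\mathrm{vol}$ on $G/G_\h$, where $\pi$ is the product of the positive coroots. The Gauss-Manin connection is differentiation in the second factor. Hence $\Res$ intertwines $\pi^{-1}\partial(\varphi|_\h)\pi$ with $\partial(\varphi|_\h)$. Let $\varphi$ be homogeneous. By Harish-Chandra's radial part formula \cite{HC}, the invariant operator $\partial(\varphi)-\pi^{-1}\partial(\varphi|_\h)\pi$ kills functions of $\mu$. So it has the form $\sum R_i\circ\ad(u_i)$. Up to sign it is its own formal adjoint for the volume $\pi^2\,\mathrm{vol}\,d\mu$ pulled back from $\g^*$. Hence Lemma \ref{lem:whitehead} applies to it, and we are done.
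\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Put $T=\Res\circ\Phi\circ t$. The lemmas give (2), (3) and the second statement of (1).

By \cite[Theorem 1.10]{ES} the source of $\Per$ is a free $\C[\h^*]^W$-module of rank $\dim H$. For regular $\mu$ the variety $\wt\CS_\mu$ is affine and symplectic, so $a\mapsto a\,\omega_\mu^d$ identifies the fibre of this module at $\mu$ with $H^*$. Thus $\Per$ is injective. Consequently $T$ is injective and strictly compatible with the filtrations, and its image has rank $\dim H$.

By (3) the image is stable under $W$-invariant difference operators with constant coefficients. On polynomials of bounded degree these realise all $W$-invariant differential operators with constant coefficients. Together with $\C[\h^*]^W$ the latter generate $\CD(\h^*)^W$ \cite{LS95}. This algebra is Morita equivalent to the simple algebra $\CD(\h^*)\rtimes W$. So the submodules and the endomorphisms of $\CP$ correspond to those of the $W$-module $H^*$. A submodule of full rank is therefore all of $\CP$, which proves bijectivity and (1).

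Finally $G^\natural$ acts on $A/[A,A]$, commuting with $Z(\g)$ and with each $\tr_V$. So it acts on $\CP$ through $\End_W(H^*)$. Comparison of leading terms shows that this is the geometric action of $\Gamma$.
\end{proof}

The Morita argument also applies to complex conjugation on $A$. It shows that conjugation is induced by an antilinear involution $\mathsf c$ of $H$ which commutes with $W$ and normalises $\Gamma$.

\section{Orthogonality Relations for Finite Dimensional Modules}\label{sec:orth}

For $\ga\in H$ and $\mu\in\h^*$ define a trace on $A_\mu$ by $T_{\ga,\mu}(a)=\langle\ga,T(a)(\mu)\rangle$. Then $T_{w\ga,w\mu}=T_{\ga,\mu}$. If $\mu$ is regular, every trace on $A_\mu$ has this form for a unique $\ga$. In particular a finite dimensional $A_\mu$-module $E$ determines a class $\ga_E$ by
\[
\Tr_E=T_{\ga_E,\mu}.
\]
Replacing $\mu$ by $w\mu$ replaces $\ga_E$ by $w\ga_E$.

By Theorem \ref{thm:trace}, tensoring with $V$ and projecting to a central character act on the traces $T_{\ga,\nu}$, for fixed $\ga$, by the same formulas as on the classes $[M(\nu)]$. Suppose for example that $\mu'\in\mu+P$ is regular and lies in the same chamber of $W(\mu)$ as $\mu$. Then translation is a Morita equivalence between $A_\mu$ and $A_{\mu'}$ which sends $T_{\ga,\mu}$ to $T_{\ga,\mu'}$. The translate $E_{\mu'}$ of $E$ thus has the same class $\ga_E$.

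Recall the exact functor $X\mapsto X_\dagger=\Wh(X\otimes_UY)$ from Harish-Chandra bimodules to $A$-bimodules \cite{Gi,Lo}. For the rest of this section we consider regular $\mu$ with $\Var(J_\mu)\subset\overline{Gf}$. By Losev's theorem (\cite{Lo}, see \cite[Theorem 4.1]{AE23})
\[
(U/J_\mu)_\dagger=\prod_{E\in\Fin(\mu)}E\otimes E^*.
\]
Here $\Fin(\mu)$ is a single $\Gamma$-orbit of finite dimensional simple $A$-modules if $|\Delta(\mu)|=2d$, and is empty otherwise. We write $\rk$ for the Hattori-Stallings rank of a perfect module.

\begin{prop}\label{prop:basis}
The classes $\ga_E$, $E\in\Fin(\mu)$, form a basis of $H_\mu$. Each $E^*$ is a perfect right $A_\mu$-module, and $\Tr_{E'}(\rk E^*)=|W(\mu)|\delta_{E,E'}$.
\end{prop}
\begin{proof}
We may assume $\mu$ dominant. By \cite{BG} the functor $X\mapsto X\otimes_UM(\mu)$ is an equivalence from Harish-Chandra bimodules with right central character $\mu$ to the part of category $\mathcal O$ with shifted weights in $\mu+P$. It commutes with $V\otimes(-)$ and sends $U/J_\mu$ to $L(\mu)$. The projective bimodules are the summands of the $V\otimes U_\mu$.

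Let $s$ be a simple reflection of $W(\mu)$. The wall crossing functor $\theta_s$ kills $L(\mu)$. So it kills $U/J_\mu$, and hence $E$. Thus $T_{\ga_E,\mu}+T_{\ga_E,s\mu}=0$, and $\ga_E\in H_\mu$.

If $X$ is a projective bimodule, then $X_\dagger$ is a finitely generated projective right $A_\mu$-module. Taking the trace of the left action of $A$ and applying $T_{\ga,\mu}$, we obtain a trace on $A$. If $[X\otimes_UM(\mu)]=\sum c_\nu[M(\nu)]$, this trace equals $\sum c_\nu T_{\ga,\nu}$. Indeed this holds for $X=\theta_{s_1}\cdots\theta_{s_r}U_\mu$, and these bimodules span the split Grothendieck group of projectives in the block of $U_\mu$, which is the only block we need. Now $U/J_\mu$ has a finite projective resolution, and $[L(\mu)]=\sum_{w\in W(\mu)}\eps(w)[M(w\mu)]$. Applying $\dagger$ to the resolution, we see that each $E^*$ is perfect and that
\[
\sum_{w\in W(\mu)}\eps(w)\,w\ga=\sum_{E\in\Fin(\mu)}T_{\ga,\mu}(\rk E^*)\,\ga_E\qquad\text{for all }\ga\in H.
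\]
So the $\ga_E$ span $H_\mu$. They are independent because the traces $\Tr_E$ are. Setting $\ga=\ga_{E'}$ gives the last claim.
\end{proof}

\begin{lemma}\label{lem:form}
There is a $W\times\Gamma$-invariant bilinear form $B$ on $H$, satisfying $B(\mathsf c\ga,\mathsf c\ga')=\overline{B(\ga,\ga')}$, such that $B(\ga_E,\ga_{E'})=|W(\mu)|\delta_{E,E'}$ for all $\mu$ and all $E,E'\in\Fin(\mu)$.
\end{lemma}
\begin{proof}
For any regular $\nu$ the algebra $U_\nu$ has finite global dimension \cite{HS}. It is free over $U(\m)$, so $\Ext^{i}_{U_\nu}(Y_\nu,N)=H^i(\m,N\otimes\C_{-\chi})=0$ for $i>0$ and Whittaker $N$. Hence Skryabin's equivalence identifies Ext groups over $A_\nu$ with Ext groups over $U_\nu$, and $A_\nu$ has finite global dimension.

We apply this to $\g\oplus\g$ over the algebraic closure of $\C(\h^*)$. It shows that at the generic point $\nu$ of $\h^*$ the diagonal $A_\nu$-bimodule is perfect. A finite projective resolution spreads out over a nonempty Zariski open set $\Omega\subset\h^*_{\mathrm{reg}}$. For $\nu\in\Omega$ the rank of the diagonal bimodule is an element
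\[
B_\nu\in(A_\nu/[A_\nu,A_\nu])^{\otimes2}=H^*\otimes H^*,
\]
and $\nu\mapsto B_\nu$ is a regular function on $\Omega$.

Perfectness and the rank of the diagonal bimodule are Morita invariant. If $\Delta(\nu)=\emptyset$, translation therefore shows that $B_\nu$ is constant on the Zariski dense set $(\nu+P)\cap\Omega$. So $B_\nu=B$ is constant on $\Omega$. Every regular $\nu$ has a translate in $\Omega$ in the same chamber, so the diagonal bimodule is perfect of rank $B$ for all regular $\nu$. The equality $A_{w\nu}=A_\nu$ gives $W$-invariance. The statements about $\Gamma$ and $\mathsf c$ hold by transport of structure. Tensoring a resolution of the diagonal bimodule with $E^*$ gives $\Tr_{E'}(\rk E^*)=B(\ga_E,\ga_{E'})$, and Proposition \ref{prop:basis} completes the proof.
\end{proof}

By Schur's lemma $B=b_\psi(\cdot|\cdot)$ on $H^\psi$ for some scalars $b_\psi$, and the $H^\psi$ are mutually orthogonal. Let $\Theta$ be the automorphism of $H$ which acts on $H^\psi$ by a square root of $b_\psi$, and by $1$ if $b_\psi\in\{0,1\}$. We define
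\[
e_E=|W(\mu)|^{-1/2}\,\Theta\ga_E.
\]
For $E\in\Fin(\mu)$ the polynomial $\nu\mapsto T_{\ga_E,\nu}(1)$ is anti-invariant under $W(\mu)$ and has degree at most $d=\deg\pi_\mu$. Hence
\begin{equation}\label{eq:dim}
T_{\ga_E,\nu}(1)=\int_{\ga_E}\frac{\omega_\nu^d}{d!}=\dim E\cdot\frac{\pi_\mu(\nu)}{\pi_\mu(\mu)}.
\end{equation}

\begin{thm}\label{thm:orth}
For real $\mu$ the vectors $e_E$, $E\in\Fin(\mu)$, form a real orthonormal basis of $H_\mu$, and $ge_E=e_{gE}$ for $g\in\Gamma$. The sign of $\Theta$ on $H^\Gamma$ can be chosen so that $\int_{e_E}\omega_\mu^d>0$ for all such $\mu$ and $E$.
\end{thm}
\begin{proof}
The form $B$ is nondegenerate on the $\Gamma$-stable space $H_\mu$. So $H_\mu$ lies in the sum $H'$ of those $H^\psi$ for which $b_\psi\ne0$, and $(e_E|e_{E'})=\delta_{E,E'}$. We must show that $e_E$ is real.

The antilinear map $\mathsf c'=\Theta\mathsf c\Theta^{-1}$ permutes the $e_E$, because conjugation permutes $\Fin(\mu)$. Consider the linear map $u(\ga)=\overline{\mathsf c'\ga}$ on $H'$. It commutes with $W$, normalises $\Gamma$ and preserves $(\cdot|\cdot)$. On each $H^\psi$ it therefore scales the invariant Hermitian form $(\ga|\bar\ga')$, and it has determinant $\pm1$. So $u$ is unitary. By \eqref{eq:springer} it is given by a unitary element of $\C[\Gamma]$. Hence it preserves $H_\mu$, and its matrix in the permutation basis $\{e_E\}$ is unitary. Since $\bar e_E=u(\mathsf c'e_E)$, the Gram matrix $(e_E|\bar e_{E'})$ is unitary. It is also positive definite, so it is the identity and $\bar e_E=e_E$.

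By \eqref{eq:dim} the real number $\int_{e_E}\omega_\mu^d$ is a positive multiple of the scalar by which $\Theta$ acts on $H^\Gamma$. This gives the last claim.
\end{proof}

Suppose now that $\Fin(\mu)\neq\emptyset$ and that $\Delta(\mu)$ is the root system of a Levi subalgebra. After conjugating by $W$, we may assume that this is the Levi factor of a standard parabolic subgroup $\mathsf P$ and that $\mu$ is dominant. Let $X_{\mathsf P}$ be the fibre of $T^*(G/\mathsf P)\to\g$ over $f$. For $x\in X_{\mathsf P}$ let $C_x\subset\CB_f$ be the fibre of the flag variety over the image of $x$ in $G/\mathsf P$.

\begin{prop}\label{prop:levi}
In this situation the vectors $e_E$ are the classes $|W(\mu)|^{-1/2}[C_x]$, $x\in X_{\mathsf P}$.
\end{prop}
\begin{proof}
Let $\z\subset\h^*$ be the orthogonal complement of $\Delta(\mu)$, and let $\rho_\mu$ be the half sum of its positive roots. Let $\CD$ be the $\C[\z]$-algebra of universally twisted differential operators on $G/\mathsf P$. We parametrise it so that its fibre at $\zeta$ has central character $\rho_\mu+\zeta$. Some weight $\rho_\mu+\zeta$ lies in $\mu+P$. For this $\zeta$ the kernel of $U\to\CD_\zeta$ is contained in $J_{\rho_\mu+\zeta}$, and the varieties of the two ideals have the same dimension. So $f$ is a Richardson element for $\mathsf P$, and $X_{\mathsf P}$ is finite.

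The parabolic $W$-algebra $\CD_\dagger$ has as its associated graded algebra the functions on the preimage of $\CS$ in $G\times^{\mathsf P}[\mathfrak p,\mathfrak p]^\perp$, see \cite{We}. This preimage is \'etale over $\z$ and is contracted to $X_{\mathsf P}$ by the Kazhdan action. So it is $X_{\mathsf P}\times\z$, and we write $x_\zeta$ for its points. It follows that $\CD_\dagger=\C[X_{\mathsf P}]\otimes\C[\z]$. We obtain characters $\phi_{x,\zeta}$ of $A$ such that, for $a\in F_nA$, the value $\phi_{x,\zeta}(a)$ is a polynomial in $\zeta$ equal to $\bar a(x_\zeta)$ plus terms of degree less than $n$.

If $\Delta(\rho_\mu+\zeta)=\Delta(\mu)$, then $\phi_{x,\zeta}\in\Fin(\rho_\mu+\zeta)$, again by comparing dimensions of varieties. The class of $\phi_{x,\zeta}$ is a rational function of $\zeta$. By translation it takes only finitely many values on a coset of $P\cap\z$, so it is a constant $\ga_x\in H_\mu$. Taking leading terms in $\phi_{x,\zeta}(a)=T_{\ga_x,\rho_\mu+\zeta}(a)$, we find that $\ga=\ga_x$ satisfies
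\begin{equation}\label{eq:lead}
\pi_\mu(\rho_\mu)\,\frac{\langle\ga,\Per(\bar a)\rangle}{\pi_\mu}\bigg|_{\zeta}=\bar a(x_\zeta)\qquad\text{for all }\bar a\in\C[\CS],\ \zeta\in\z.
\end{equation}
This condition determines $\ga\in H_\mu$. Indeed $\Per$ is surjective, and at a generic $\zeta\in\z$ an element of $\CP$ can have any $W(\mu)$-equivariant jet.

The class $[C_x]$ lies in $H_\mu$, because $C_x$ is a union of lines of type $s$ for each simple reflection $s\in W(\mu)$. In $\wt\CS_\zeta$ it is represented by the flag variety of the Levi factor lying over $x_\zeta$. On this cycle $\bar a$ is constant and $\omega_\zeta$ vanishes. So for $\nu$ near $\zeta$ the integral of $(\bar a-\bar a(x_\zeta))\omega_\nu^d$ over $[C_x]$ is $O(|\nu-\zeta|^{d+1})$. Since $\int_{[C_x]}\omega_\nu^d/d!=\pi_\mu(\nu)/\pi_\mu(\rho_\mu)$, the class $[C_x]$ satisfies \eqref{eq:lead}. Thus $\ga_x=[C_x]$.

By translation and the transitivity of $\Gamma$, the $[C_x]$ are exactly the classes $\ga_E$. The $C_x$ are disjoint smooth Lagrangians of Euler characteristic $|W(\mu)|$. Hence $B$ and $(\cdot|\cdot)$ agree on $H_\mu$, and $\Theta$ is the identity there.
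\end{proof}

\section{The ``$-$''-Reduction of Whittaker Modules}\label{sec:reduction}

In this section $k$ is any noncritical level. We extend the ``$-$''-reduction of \cite{FKW,A11} to modules with Whittaker top component. For principal $f$ compare Raskin's affine Skryabin theorem \cite{Ra}.

The universal algebra $\W^k=\W^k(\g,f)$ is the cohomology of a dg vertex superalgebra $(C,\mathsf d)$. This is the tensor product of $V^k(\g)$ with charged fermions $\varphi_\alpha,\varphi^\alpha$, indexed by a basis of $\g_{>0}$, and neutral fields $\Phi_\alpha$, indexed by a basis of $\g_{1/2}$. We index modes by conformal weight, so that in a Ramond twisted module all indices are integers. The Ramond twisted Zhu algebra $A(C)$ is the tensor product of $U$, a Clifford algebra and a Weyl algebra. That of $\W^k$ is $H^0(A(C))=A$, and its filtration by conformal weight is the Kazhdan filtration \cite{DSK}. We write $[u]\in A$ for the class of $u\in\W^k$.

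Let $X=\bigoplus_{n\ge0}X_n$ be a graded $\wh\g$-module of level $k$. Twist it by spectral flow along $x_0$, and tensor it with the Ramond Fock module whose top component is $\bigwedge\g_{>0}^*\otimes(U(\g_{>0})\otimes_{U(\m)}\C_{-\chi})$. We obtain a Ramond twisted dg $C$-module $C(X)$, and its cohomology $H^\bullet_-(X)$ is a graded Ramond twisted $\W^k$-module. By Poincar\'e duality and Shapiro's lemma, after a shift of cohomological degree, the top component of $H^\bullet_-(X)$ is $H^\bullet(\m,X_0\otimes\C_{-\chi})$. If $X_0$ is Whittaker this is the $A$-module $\Wh(X_0)$, placed in degree $0$; see \cite[Appendix]{DSK} and \cite[Section 3]{A15b}.

For a $\g$-module $N$ let $\Ind N$ and $\Coind N$ be the induced and coinduced graded $\wh\g$-modules with top component $N$. Let $\wh L(N)$ be the image of $\Ind N\to\Coind N$. For an $A$-module $E$ let $\bM(E)$ be the $\W^k$-module induced from $E$. If $E$ is simple, let $\bL(E)$ be its simple graded quotient.

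\begin{thm}\label{thm:reduction}
On graded $\wh\g$-modules whose graded pieces are Whittaker, $H^i_-=0$ for $i\ne0$, and so $H^0_-$ is exact. Let $N$ be Whittaker and $E=\Wh(N)$. Then $H^0_-(\Ind N)=\bM(E)$, and this module is freely spanned over $E$ by ordered monomials in the negative modes of the $\ell+2d$ free generators of $\W^k$. If $N$ is simple then $H^0_-(\wh L(N))=\bL(E)$.
\end{thm}
\begin{proof}
We use the structure of $C$ found in \cite{KW04}, see also \cite[Section 5]{DSK}. Let $J^{(v)}$, $v\in\g$, be the currents corrected by the ghost terms. The element $\mathsf d\varphi_\alpha$ is the corresponding current of $\g_{>0}$ plus a constant or a neutral field. The $J^{(v)}$ with $v\in\g_{\le0}$, the $\varphi^\alpha$ and the $\Phi_\alpha$ generate a dg subalgebra $C^-$, and they have positive conformal weights. The free generators $W^i$ of $\W^k$ are represented by cocycles in $C^-$ with leading terms $J^{(v_i)}$, where $\{v_i\}$ is a basis of $\g^f$.

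Let $K^+$ be the span of the $\varphi_\alpha$ and their differentials. Let $K^-$ be the span of the $\Phi_\alpha$, the $J^{(v)}$ with $v\in[e,\g_{\le-1}]$, and their differentials. Modulo derivatives and products, these last differentials form a basis of the span of the $\varphi^\alpha$. Thus $K^\pm$ are acyclic complexes, and $K^-$ together with the $W^i$ strongly generates $C^-$.

Let $X$ be an $A(C)$-module, and let $M_C(X)$ be the $C$-module induced from it. Acting by symmetrised products on the first two factors and by ordered products on the third, we get a map
\begin{equation}\label{eq:pbw}
\operatorname{Sym}(K^+_{<0})\otimes\operatorname{Sym}(K^-_{<0})\otimes\C[W^i_{-n}\mid n>0]\otimes X\to M_C(X),
\end{equation}
where $K^\pm_{<0}$ denotes the space of negative modes. This map is surjective by the usual reordering argument, applied twice. First we move the modes of $K^+$ to the left, by induction on an auxiliary weight in which currents have weight $1$ and free fields have weight $1/2$. Then we reorder inside the $C^-$-submodule generated by $X$, by induction on conformal weight.

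The old and the new generating sets have the same numbers of even and of odd elements. For $X=A(C)$, each graded piece of \eqref{eq:pbw} is therefore a surjection between free right modules of equal finite rank over a Noetherian ring. So it is bijective. By tensoring, \eqref{eq:pbw} is bijective for every $X$.

Now take for $X$ the top component of $C(\Ind N)$, so that $M_C(X)=C(\Ind N)$. Then \eqref{eq:pbw} is a chain map, and the K\"unneth formula gives $H^\bullet_-(\Ind N)=\C[W^i_{-n}]\otimes E$. The same monomials span $\bM(E)$, so $H^0_-(\Ind N)=\bM(E)$.

The graded dual of $C(\Coind N)$ is a right module over the modes of $C$, induced from its top component, and the same argument applies to it. It shows that $H^\bullet_-(\Coind N)$ lies in cohomological degree $0$, and that each of its nonzero graded submodules meets the top component.

Let $X$ now be any graded $\wh\g$-module with Whittaker pieces. The kernels and cokernels of $\Ind X_0\to X$ and $X\to\Coind X_0$ vanish in degree $0$. By the long exact sequences and induction on $n$, the first map gives $H^{i}_-(X)_n=0$ for $i>0$, and the second gives the same for $i<0$.

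By exactness $H^0_-(\wh L(N))$ is a quotient of $\bM(E)$ and a submodule of $H_-^0(\Coind N)$, and it has top component $E$. For simple $E$ it is therefore $\bL(E)$.
\end{proof}

Suppose that $E$ has central character $\mu$. Adding the contributions of the three tensor factors of $C(\Ind N)$, we find that $L_0-c/24$ acts on the top component of $\bM(E)$ by
\begin{equation}\label{eq:weight}
\Big(\frac{|\mu|^2}{2\ka}-\frac{\dim\g}{24}\Big)+\frac{\dim\g_{>0}}{12}-\frac{\dim\g_{1/2}}{24}=\frac{|\mu|^2}{2\ka}-\frac{\ell+2d}{24}.
\end{equation}

\begin{lemma}\label{lem:verma}
Let $u\in\W^k$ be a sum of vectors of weight at most $n$. There is a formal power series $R_u\in T([u])+\CP_{n-1}[[e^{2\pi i\tau}]]$ with the following property. For every finite dimensional $A_\mu$-module $E$ with $\Tr_E=T_{\ga,\mu}$,
\[
\Tr_{\bM(E)}u_0e^{2\pi i\tau(L_0-c/24)}=\eta(\tau)^{-\ell-2d}\,\langle\ga,R_u(\mu)\rangle\,e^{\pi i\tau|\mu|^2/\ka}.
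\]
For the vacuum vector $R_u=T(1)$.
\end{lemma}
\begin{proof}
We have $\bM(E)=\bM(A)\otimes_AE$, and the ordered monomials $w_I$ form a basis of the right $A$-module $\bM(A)$. Let $|I|$ be the sum of the conformal weights of the generators occurring in $w_I$. Filter $\bM(A)$ by the spaces $\sum_Iw_IF_{s-|I|}A$. A mode of a vector of weight $r$ raises this filtration by at most $r$. The commutator of modes of vectors of weights $r$ and $r'$ is a sum of modes of vectors of weight at most $r+r'-1$. Hence each diagonal entry of the matrix of $u_0$ lies in $[u]+F_{n-1}A$. We sum these entries in each degree, apply $T$, and multiply the generating series by $\prod_{j\ge1}(1-e^{2\pi ij\tau})^{\ell+2d}$. The result is $R_u$.
\end{proof}

\section{Characters of Exceptional $\W$-Algebras}\label{sec:char}

From now on $k$ is admissible and $f\in\mbo_q$. Every $\mu\in\CA$ is then real and regular with $\Var(J_\mu)\subset\overline{Gf}$ \cite[Section 3]{AE23}, so Section \ref{sec:orth} applies to it. For $E\in\Fin(\mu)$ put
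\[
\mathcal F_E(u,\tau)=\Tr_{\bL(E)}u_0e^{2\pi i\tau(L_0-c/24)}.
\]

\begin{thm}\label{thm:char}
The modules $\bL(E)$, for $\mu\in\CA/W$ and $E\in\Fin(\mu)$, form a complete list of the simple Ramond twisted $\W$-modules. With $R_u$ as in Lemma \ref{lem:verma}, we have the identity of formal series
\begin{equation}\label{eq:weylkac}
\mathcal F_E(u,\tau)=\frac{\eta(\tau)^{-\ell-2d}}{|W(\mu)|}\sum_{w\in\wh W(\mu)}\eps(w)\,\langle\ga_E,R_u(w\mu)\rangle\,e^{\pi i\tau|w\mu|^2/\ka}.
\end{equation}
\end{thm}

Taking for $u$ the vacuum vector and using \eqref{eq:dim}, we obtain the formula of Main Theorem \ref{main:char}.

\begin{proof}
We may assume $\mu$ dominant. Let $\mathcal O'$ be the category of finite direct sums of modules $L(x)$, with $x\in\mu+Q$ regular and dominant. These simple modules have distinct central characters and no self-extensions in $\mathcal O$. By the Weyl character formula for $W(\mu)$, the composition factors of $\g\otimes L(x)$ are again of this form. So $\mathcal O'$ is semisimple and stable under $\g\otimes(-)$.

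Put $N=Y\otimes_AE$. Define a functor $\Psi$ from $\mathcal O'$ to Whittaker modules by taking the corresponding bimodule under the Bernstein-Gelfand equivalence and tensoring it over $U$ with $N$. It is exact, since $\mathcal O'$ is semisimple. It commutes with tensoring by finite dimensional modules and with the action maps $\g\otimes X\to X$. Also $\Psi L(\mu)=N$, and hence $\Wh\Psi L(x)$ is the translate $E_x$.

A graded $\wh\g$-module structure is a family of $\g$-maps $\g\otimes X_n\to X_{n-m}$ satisfying the commutation relations. So $\Psi$ lifts to an exact functor on graded $\wh\g$-modules with pieces in $\mathcal O'$. It commutes with $\Ind$ and $\Coind$, and hence with $\wh L$. By Theorem \ref{thm:reduction} the exact functor $H^0_-\Psi$ sends $\Ind L(x)$ to $\bM(E_x)$ and $\wh L(L(x))$ to $\bL(E_x)$.

Grouping the terms of the Kac-Wakimoto character formula \cite{KW88} into $W(\mu)$-orbits, we get
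\[
[\wh L(L(\mu))]=\sum\eps(w)[\Ind L(w\mu)].
\]
Here the sum is over those $w\in\wh W(\mu)$ for which $w\mu$ is dominant for $\g$. This is an identity between multiplicities of composition factors, and it is finite in each degree. We apply $H^0_-\Psi$ and take traces. Since $\Tr_{E_x}=T_{\ga_E,x}$ and $\ga_E\in H_\mu$, Lemma \ref{lem:verma} gives \eqref{eq:weylkac}.

By \cite[Theorem 4.2]{AE23} the Drinfeld-Sokolov reduction $V$ of $V_k(\g)$ has semisimple Zhu algebra, and its simple Ramond twisted modules are the $\bL(E)$. It remains to check that $V$ equals its simple quotient $\W$. We adapt the argument of \cite[Theorem 7.9]{AE23}. By the linkage principle for $\wh\g$ and the exactness of $H^0_-\Psi$, the composition factors of $\bM(E)$ other than its head are modules $\bL(E_x)$ with $x\in\wh W(\mu)\mu$ and $|x|>|\mu|$. Such an $x$ is not in $\CA$, so these factors are not $V$-modules. Hence an extension of simple $V$-modules splits if the quotient has the smaller conformal weight. The opposite case follows by taking contragredients. The case of equal weights follows from semisimplicity of the Zhu algebra. Thus Ramond twisted $V$-modules of finite length are semisimple.

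The element $f$ is distinguished, and hence even, in a Levi subalgebra. So there is $v$ in the centre of this Levi subalgebra such that $x_0+v\in\check P$. Spectral flow \cite{Li} along the current of $v$ is then an equivalence between untwisted and Ramond twisted modules. Since $V$ is lisse, the spanning set of \cite{GN} shows that the flow of $V$ has finite dimensional weight spaces, with weights bounded below. As there are finitely many simple modules, it has finite length. So $V$ is a semisimple $V$-module, and $V_0=\C$ implies that it is simple.
\end{proof}

\section{$S$-Matrices of Exceptional $\W$-Algebras}\label{sec:S}

Let $\mathcal F(u,\tau)$ be the column vector of the functions $\mathcal F_E(u,\tau)$. By \cite[Theorem 5.1]{AE23} it is holomorphic on the upper half plane, and there is a matrix $S$ such that
\begin{equation}\label{eq:zhu}
\mathcal F(u,-1/\tau)=\tau^nS\,\mathcal F(u,\tau)\qquad\text{whenever }L_{[0]}u=nu.
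\end{equation}
Here $L_{[0]}$ is Zhu's grading operator, which is $L_0$ plus operators lowering the weight. The $T$-matrix is given by \eqref{eq:weight}.

\begin{lemma}\label{lem:unitary}
The matrix $S$ is unitary.
\end{lemma}
\begin{proof}
Let $\W^{\mathrm{ev}}\subset\W$ be the subalgebra of integral weights. It is strongly rational by \cite[Section 5.1]{Mc}, so its $S$-matrix $S^{\mathrm{ev}}$ is unitary \cite{Hu,DLN}. If $\W=\W^{\mathrm{ev}}$ we are done. Otherwise the parity automorphism is the exponential of the zero mode of the current $v$ above, so every $\bL(E)$ is $\Z/2$-graded. By the usual Clifford theory its two halves $\bL(E)^\pm$ are simple $\W^{\mathrm{ev}}$-modules, and all these modules are pairwise non-isomorphic. The sums $[\bL(E)^+]+[\bL(E)^-]$ are orthogonal vectors of equal length. By \eqref{eq:zhu} their span is invariant under $S^{\mathrm{ev}}$, which acts on it by the matrix $S$.
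\end{proof}

Let $\mathcal R$ be the space of functions $\phi:\DD\to H$ such that
\[
\phi((w,y)\cdot x)=\eps(w)\eps(y)\,y\phi(x)\qquad\text{for all }w,y\in W.
\]
By Lemma \ref{lem:orbits}, evaluation identifies $\mathcal R$ with $\bigoplus_{\mu\in\CA/W}H_\mu$. So $\mathcal R$ has a basis $\{\phi_E\}$, where $\phi_E$ is supported on the orbit of $\mu$ and $\phi_E(\mu)=\ga_E$. The Fourier transform
\[
(\mathsf S\phi)(x')=i^d|\DD|^{-1/2}\sum_{x\in\DD}e^{-2\pi i(x,x')/\ka}\phi(x)
\]
preserves $\mathcal R$, because $W\times W$ acts by isometries. Define a matrix $S'$ by $\mathsf S\phi_E=\sum_{E'}S'_{E,E'}\phi_{E'}$.

\begin{thm}\label{thm:S}
We have $S=S'$, and this matrix is given by \eqref{eq:S}.
\end{thm}
\begin{proof}
The operator $\mathsf S$ is unitary and commutes with $\Theta$. By Theorem \ref{thm:orth} the functions $\Theta\phi_E$ are orthogonal for the Hermitian product, and they all have norm $|W|$. So $S'$ is unitary. Evaluation at $\mu'$ gives
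\[
S'_{E,E'}=\frac{i^d}{\sqrt{|\DD|\,|W(\mu)|\,|W(\mu')|}}\sum_{w,y\in W}\eps(w)\eps(y)\,(ye_E|e_{E'})\,e^{-2\pi i(w\nu-\ka y\beta,\ \nu'-\ka\beta')/\ka}.
\]
Since $(w\nu,\beta')\equiv(\nu,\beta')$ and $(y\beta,\nu')\equiv(\beta,\nu')$ modulo $\Z$, this is the right hand side of \eqref{eq:S}.

For $R\in\CP$ let $\vartheta_R$ be the column vector with entries
\[
\vartheta_R^E(\tau)=\frac{\eta(\tau)^{-\ell-2d}}{|W|}\sum_{x\in\Lambda}\langle\phi_E(x),R(x)\rangle\,e^{\pi i\tau|x|^2/\ka}.
\]
Let $\mathcal M$ be the field of meromorphic functions on the upper half plane. For $n\in\Z$ let $\CU_n$ be the $\mathcal M$-span of the $\vartheta_R$ with $R\in\CP_n$. Then $\CU_{-1}=0$. The first coefficient of $\vartheta^E_{T(a)}$ is $\Tr_E(a)$, and the traces $\Tr_E$ are linearly independent. So for large $n$ the space $\CU_n$ consists of all column vectors over $\mathcal M$.

Let $R\in\CP$ be homogeneous of degree $n+d$. Poisson summation on the cosets of $\Lambda'$ produces a factor $(-i\tau)^{\ell/2}\tau^{n+d}$, together with terms involving the iterated Laplacians of $R$. These lie in $\CP_{n-1}$. The power of $\eta$ produces a factor $(-i\tau)^{-\ell/2-d}$. Writing $\iota$ for the substitution $\tau\mapsto-1/\tau$, we obtain
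\begin{equation}\label{eq:poisson}
\iota\vartheta_R\in\tau^nS'(\vartheta_R+\CU_{n-1}),\qquad\text{and hence}\qquad\iota\,\CU_n\subset S'\CU_n.
\end{equation}

By Theorem \ref{thm:trace} there is $u\in\W^k$ with $L_{[0]}u=nu$ and $T([u])\in R+\CP_{n-1}$. The support of $\phi_E$ in $\Lambda$ is a disjoint union of $|W/W(\mu)|$ conjugates of $\wh W(\mu)\mu$. So \eqref{eq:weylkac} says that $\mathcal F(u)-\vartheta_R$ is a combination of finitely many $\vartheta_{R'}$, $R'\in\CP_{n-1}$, whose coefficients are formal power series. The entries of all these vectors are convergent Puiseux series in $e^{2\pi i\tau}$. Solvability of a linear system does not change under field extension, so
\[
\mathcal F(u)\in\vartheta_R+\CU_{n-1}.
\]
By induction on $n$, the space $\CU_n$ is spanned by such vectors $\mathcal F(u)$ of weights at most $n$. From \eqref{eq:zhu} and \eqref{eq:poisson} we now get
\[
\tau^nS\mathcal F(u)=\iota\mathcal F(u)\in\tau^nS'(\mathcal F(u)+\CU_{n-1}).
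\]
Hence $(S'^{-1}S-1)\,\CU_n\subset\CU_{n-1}$ for all $n$, and the constant matrix $S'^{-1}S$ is unipotent. By Lemma \ref{lem:unitary} it is also unitary. So it is the identity.
\end{proof}

\section{The Action of the Component Group}\label{sec:component}

We now make the vectors $e_E$ explicit. Let $\mu\in\CA$ with $|\Delta(\mu)|=2d$.

\begin{thm}\label{thm:explicit}
At least one of the following holds.
\begin{enumerate}
\item $\Delta(\mu)$ is the root system of a Levi subalgebra. Then the $e_E$ are given by Proposition \ref{prop:levi}.
\item $\dim H_\mu\le2$. Then the $e_E$ are $v_1$, or else $(v_1\pm v_2)/\sqrt2$. Here $v_1$ is the real $\Gamma$-invariant unit vector of $H_\mu$ with $\int_{v_1}\omega_\mu^d>0$, and $v_2$ is a real unit vector of $H_\mu$ orthogonal to it.
\item $\g=E_8$, $q=9$, $\Delta(\mu)$ has type $3A_2+A_1$, and $\dim H_\mu=3$. Then the properties in Theorem \ref{thm:orth} determine the $e_E$ up to one change of sign on $(H^\Gamma)^\perp$, common to all such $\mu$. This sign does not affect \eqref{eq:S}.
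\end{enumerate}
In classical types (2) always holds.
\end{thm}
\begin{proof}
The description in (2) is immediate from Theorem \ref{thm:orth}, so we may assume $|\Gamma|>2$. We use the list of the orbits $\mbo_q$ in \cite{A15a}.

In classical types $|\Gamma|>2$ occurs only for the following partitions, with the displayed parts distinct: $[q^m,s,1]$ in type $B$ with $q$ and $m$ odd; $[q^m,q-1,s,1]$ in type $B$ with $q$ even; $[r+1,r^m,r-1,s]$ in type $C$ with $q=2r$ and $r$ odd; and $[q+1,q^m,q-1,s,1]$ in type $D$ with $q$ even. In each case $\Gamma=(\Z/2)^2$, and the symbol of the orbit has three intervals (four in type $D$), all of odd length. By \cite[Sections 12, 13]{Lu} only three of the four characters of $\Gamma$ occur in $H$. So $\Gamma$ cannot act freely on $\Fin(\mu)$, and (2) holds.

The remaining cases are as follows.
\[
\begin{array}{c|ccccccc}
\mbo_q&G_2(a_1)&F_4(a_3)&D_4(a_1)\subset E_6&E_7(a_5)&E_8(a_7)&E_8(b_6)&E_8(a_6)\\\hline
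q&4,5,6,9&5,6&4&6&6&9&10,11\\
2d&2&8&14&14&32&20&16
\end{array}
\]
Up to conjugacy, the coroots of $\Delta(\mu)$ form the subsystem obtained by deleting a set of nodes from the extended Dynkin diagram of $\Delta^\vee$. This is a Levi subsystem unless the marks of the deleted nodes have a common factor. Subsystems of the latter kind have $4$ or $6$ roots in $G_2$. They have $4$, $6$ or at least $10$ roots in $F_4$, they have $8$ or at least $16$ in $E_6$, and they have $8$, $10$ or at least $16$ in $E_7$. None has $2d$ roots, so (1) holds in these types.

In $E_8$ we take $\beta$ in the fundamental alcove of level $q$. The deleted nodes are the support of the labels $s_i$ of $\beta$, which satisfy $\sum a_is_i=q$, where the $a_i$ are the marks. A support whose marks have a common factor leaves at least $34$ roots if $q=6$, and at least $18$ roots if $q=10$. No such support exists if $q=11$. So (1) holds for these $q$.

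Let $q=9$. Exactly one $\beta$ leaves a subsystem with $20$ roots which is not of Levi type. Its labels are $1$ on the nodes of marks $3$ and $6$ of the long arm, and the subsystem is $3A_2+A_1$. Here $\Gamma=S_3$. The Springer representations of its trivial, two dimensional and sign characters are $\phi_{2240,10}$, $\phi_{175,12}$ and $\phi_{840,13}$ \cite[Section 13.3]{Ca}. The element $-1\in W$ acts on them by $1$, $1$ and $-1$. Since $d$ is even, Theorem \ref{thm:S} shows that $S^2$ acts on $H_\mu\subset\mathcal R$ through this element. The orbit is even, so $S^2$ is the permutation matrix of charge conjugation. If $\Gamma$ acted freely on $\Fin(\mu)$, then $S^2$ would be the reflection of $\C[S_3]$ in the sign vector, and this is not a permutation. So $\dim H_\mu\le3$.

If $\dim H_\mu=3$, the component of $e_E$ orthogonal to $H^\Gamma$ has known length and lies on the line fixed by the stabiliser of $E$. This leaves one sign. All $\mu$ of this type are related by $W$ and by translation, so the sign is common to them. Any other $\mu$ with $|\Delta(\mu)|=20$ is of Levi type. Its root system has rank at least $5$, since at most four labels are nonzero, and so it has type $A_3+A_2+A_1$. This is the type of $\g_0$. The corresponding map $T^*(G/\mathsf P)\to\overline{\mbo}_9$ is birational, so $H_\mu\subset H^\Gamma$ by Proposition \ref{prop:levi}. The change of sign is therefore induced by a $W$-equivariant isometry of $H$ which fixes all the other $e_E$, and it leaves \eqref{eq:S} unchanged.
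\end{proof}

If one of the two modules is fixed by $\Gamma$, the Springer fibre can be eliminated from \eqref{eq:S}. For homogeneous polynomials of equal degree put $\langle a,b\rangle=\partial(a)b$.

\begin{cor}
If $|\Fin(\mu)|=1$, then
\[
(ye_E|e_{E'})=\frac{\langle y\pi_\mu,\pi_{\mu'}\rangle}{\sqrt{|\Fin(\mu')|\,\langle\pi_\mu,\pi_\mu\rangle\langle\pi_{\mu'},\pi_{\mu'}\rangle}}.
\]
\end{cor}
\begin{proof}
We have $e_E\in H^\Gamma$, and the projection of $e_{E'}$ to $H^\Gamma$ has length $|\Fin(\mu')|^{-1/2}$. Pairing with $\Per(1)$ embeds the irreducible $W$-module $H^\Gamma$ into $\C[\h^*]$, isometrically up to a scalar. By \eqref{eq:dim} it sends these two vectors to positive multiples of $\pi_\mu$ and $\pi_{\mu'}$.
\end{proof}

\section{Fusion Rules}\label{sec:fusion}

We label the simple untwisted $\W$-modules by the indices $E$, using spectral flow along $v$. If $f$ is even we take $v=0$. Let $o$ be the label of $\W$ itself. For even $f$ it is the unique element of $\Fin(\rho-\ka x_0)$, by \cite[Theorem 7.8]{AE23}.

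\begin{thm}\label{thm:fusion}
With $S$ given by \eqref{eq:S}, the fusion rules of $\W$ are
\begin{equation}\label{eq:verlinde}
N_{E_1,E_2}^{E_3}=\sum_E\frac{S_{E_1,E}\,S_{E_2,E}\,\overline{S_{E_3,E}}}{S_{o,E}}.
\end{equation}
If $o$ is replaced by any index for which all these sums are defined and are nonnegative integers, the resulting based ring is isomorphic to the fusion ring. Thus \eqref{eq:S} determines the fusion ring for every $f$.
\end{thm}
\begin{proof}
If $\W=\W^{\mathrm{ev}}$ then \eqref{eq:verlinde} is Huang's theorem \cite{Hu}, since spectral flow is fusion with a simple current \cite{Li}.

Otherwise the odd part $\mathsf J$ of $\W$ is a simple current of $\W^{\mathrm{ev}}$, and it exchanges the two halves of each simple module, twisted or not. The column of $S^{\mathrm{ev}}$ indexed by $\bL(E)^+$ defines a character of the fusion ring of $\W^{\mathrm{ev}}$. Its value on $\mathsf J$ is $1$, because the value $-1$ would make the column of $S$ indexed by $E$ vanish. Induction from $\W^{\mathrm{ev}}$ to $\W$ is monoidal \cite{CKM}, so we obtain a character of the fusion ring of $\W$. Spectral flow is again fusion with a simple current of $\W^{\mathrm{ev}}$, so this character is $E_1\mapsto S_{E_1,E}/S_{o,E}$. Unitarity of $S$ now gives \eqref{eq:verlinde}.

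Replacing $o$ by $o'$ replaces the product $E_1\cdot E_2$ by $E_1\cdot E_2\cdot(o')^{-1}$. If the new structure constants are nonnegative integers, then the fusion matrix of $o'$ and its inverse both have nonnegative integer entries. So it is a permutation matrix, and it gives the isomorphism.
\end{proof}

We close with an example in which $\Gamma$ moves modules. Let $\g=G_2$ and $\ka=4/5$. Then $f$ is subregular, $\Gamma=S_3$, $|\DD|=1200$ and $c=-66/5$. The Springer fibre is a configuration of projective lines of type $D_4$, and $\Gamma$ permutes the three outer lines. Let $\varpi^\vee_l$ and $\varpi^\vee_s$ be the fundamental coweights of the long and the short simple root. The classes in $\CA/W$ with $|\Delta(\mu)|=2$ are those of $\mu=\rho-\ka\beta$ for the following $\beta$.
\[
\begin{array}{c|cccc}
\beta&\varpi_l^\vee&\rho^\vee&\varpi_s^\vee&2\varpi_l^\vee\\\hline
\text{roots in }\Delta(\mu)&\text{short}&\text{long}&\text{long}&\text{short}\\
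|\Fin(\mu)|&1&3&3&1\\
\text{conformal weight}&0&-1/5&-2/5&-3/5
\end{array}
\]
So there are eight simple modules but only four distinct characters. The two dimensional representation of $\Gamma$ occurs twice in $\mathcal R$. Its Springer representation is the character of $W$ which is $-1$ on long reflections and $1$ on short ones. On the multiplicity space, which the characters do not detect, \eqref{eq:S} gives
\[
\frac2{\sqrt5}\begin{pmatrix}\sin\frac{2\pi}5&\sin\frac\pi5\\[1mm]\sin\frac\pi5&-\sin\frac{2\pi}5\end{pmatrix}.
\]
The central charge, the conformal weights and this block agree with those of $\mathrm{Vir}_{2,5}^{\otimes3}$, with $S_3$ permuting the tensor factors.

\end{document}
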